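\documentclass[12pt]{article}

\usepackage{amsfonts,amsmath,amssymb,amsthm,enumerate}

\def\parti{\partial^{\text{in}}}
\def\parto{\partial^{\text{out}}}
\def\Z{\mathbb Z}
\def\R{\mathbb R}
\def\P{\mathbb P}
\def\E{\mathbb E}
\def\cC{\mathcal C}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\begin{document}

\title{Two-arm probabilities and almost open paths in critical percolation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study site percolation on $\Z^d$, $d\geq 2$. We prove that the probability that two neighbours of the origin are joined to distance $n$ by distinct clusters is at most of order $n^{-\gamma}\log n$, where $\gamma=\max\{2/3,\,d/(d+2)\}$. The argument of Aizenman, Kesten and Newman gives the exponent $1/2$. Cerf's improvement gives $12/23$ for $d=3$ and tends to $1/2$ as $d$ grows.

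The proof plays the classical upper bound against a new lower bound: if there are many long clusters, then they touch each other in many places. This comes from a resampling argument and a consequence of Brouwer's fixed point theorem.

Resampling, combined with reflections, also gives a Russo--Seymour--Welsh type estimate in every dimension: at criticality, the number of closed sites needed to cross a box of fixed shape in the long direction is tight. Moreover, with probability at least of order $n^{-(d-1)}$, two given points at distance $n$ are joined by a path with at most $d$ closed sites.
\end{abstract}

\section{Introduction and statement of the main results}

Let $d\geq2$, let $\P_p$ be site percolation on $\Z^d$ with parameter $p$, and let $p_c$ be its critical value. We write $\|x\|=\max_i|x_i|$ and $\Lambda(n)=[-n,n]^d\cap\Z^d$. For $n\geq1$, the \emph{two-arm event} $\mathcal A(n)$ occurs if, in the configuration restricted to $\Lambda(n)$, two neighbours of $0$ belong to distinct open clusters that both reach the boundary of $\Lambda(n)$. Our main result is the following.

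\begin{thm}\label{twoarm}
Let
\[
\gamma=\gamma(d)=\max\Big\{\frac23,\ \frac{d}{d+2}\Big\}.
\]
There is a constant $C=C(d)$ such that for all $p\in[0,1]$ and all $n\geq2$,
\[
\P_p(\mathcal A(n))\leq C\,\frac{\log n}{n^{\gamma}} .
\]
\end{thm}

The case of interest is $p=p_c$ in intermediate dimensions, such as $3$--$6$. In the plane the exponent is known to exceed $1$, see \cite{BN}. For bond percolation in high dimensions it is at least $4$, by \cite{KN11} and the BK inequality.

For general $d$, the uniqueness proof of Aizenman, Kesten and Newman \cite{AKN}, see also \cite{GGR}, gives the exponent $1/2$. Cerf obtained the following improvement.

\begin{thm}[Cerf \cite{C15}]\label{cerf}
For every $d\geq 2$,
\[
\limsup_{n\to\infty}\frac{\log\P_{p_c}(\mathcal A(n))}{\log n}\leq-\frac{2d^2+3d-3}{4d^2+5d-5}.
\]
\end{thm}

His proof uses a polynomial lower bound for point-to-point connection probabilities. Van den Berg and Don \cite{BD} improved that lower bound to
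\begin{equation}\label{bd}
\P_{p_c}\big(0\leftrightarrow x\text{ in }\Lambda(4\|x\|)\big)\geq c\,\|x\|^{-d^2},
\end{equation}
and noted that this raises Cerf's exponent slightly. We know of no later improvement in the literature. For $d=3$ and $d=6$, Theorem \ref{cerf} gives about $0.522$ and $0.515$, while Theorem \ref{twoarm} gives $2/3$ and $3/4$. As $d\to\infty$, Cerf's exponent tends to $1/2$. Ours tends to $1$, the exponent that the argument of Burton and Keane \cite{BuK} gives for \emph{three} arms.

The proof also bounds the number of crossing clusters, for which the trivial bound has order $n^{d-1}$.

\begin{cor}\label{number}
For all $p$ and all $n\geq2$, the expected number of open clusters of $\Lambda(20n)$ that meet both $\Lambda(n)$ and the boundary of $\Lambda(20n)$ is at most $C\,n^{d-1-\gamma/2}\sqrt{\log n}$, where $C=C(d)$.
\end{cor}

Our other two results concern the existence of connections at $p_c$. Hammersley's inequality \cite{H57} shows that at each distance $n$ \emph{some} point is joined to $0$ with probability at least of order $n^{-(d-1)}$. Kesten \cite[Theorem 5.1]{K82} showed that flat boxes are crossed in the \emph{short} direction with probability bounded away from $0$. One would like to have these estimates for every point and for the long direction. We obtain both if the path may use a bounded number of closed sites.

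\begin{thm}\label{rsw}
Let $\rho\geq1$, and let $T_n$ be the smallest number of closed sites on a path that crosses $[0,\lceil\rho n\rceil]\times[0,n]^{d-1}$ in the first coordinate direction. There are positive constants $c$ and $C$, depending only on $d$ and $\rho$, such that for all $n\geq1$ and $k\geq0$,
\[
\P_{p_c}(T_n>k)\leq Ce^{-ck}.
\]
\end{thm}

\begin{thm}\label{point}
There is a constant $c=c(d)>0$ such that the following holds for every $x\neq0$. With $\P_{p_c}$-probability at least $c\,\|x\|^{-(d-1)}$, there is a path from $0$ to $x$ in $\Lambda(3d^2\|x\|)$ with at most $d$ closed sites.
\end{thm}

\medskip\noindent
{\bf Remarks:}

(i) The motivation of \cite{C15} and \cite{BD} was the absence of percolation at $p_c$. This has recently been proved through the inequality conjectured by Kozma and Nitzan \cite{KN24}; see \cite{BR26,G26} for expositions. We do not use it. Two-arm bounds remain the main quantitative form of uniqueness of large clusters; see for instance \cite{DKT,Hu20,P26}.

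(ii) Theorem \ref{twoarm} is not expected to be sharp. We have not been able to remove the closed sites from Theorems \ref{rsw} and \ref{point}. So the Russo--Seymour--Welsh estimate for \emph{open} paths, and \eqref{bd} with exponent $d-1$, are not proved here.

(iii) Opening the closed sites by sprinkling, as in \cite{ACCFR}, turns Theorem \ref{rsw} into a bound for open paths that is uniform in the scale. There is a $K=K(d,\rho)$ such that $\P_p(T_n=0)\geq\frac12(p-p_c)^K$ for all $p>p_c$ and all $n$.

(iv) For the Ising model, one passes from some point to every point with the reflection inequality of Messager and Miracle-Sol\'e \cite{MMS}. Its analogue for percolation on general graphs with a mirror symmetry is the bunkbed conjecture, which is false \cite{GPZ}. Proposition \ref{mms} below is a substitute that pays one closed site per reflection.

\subsection{Main ideas in the proofs}

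We ignore constants and logarithms. Write $a(n)=\P_p(\mathcal A(n))$, and let $\lambda$ be the number, per unit volume, of clusters that cross an annulus of size $n$. The argument of \cite{AKN} gives
\begin{equation}\label{idea1}
a(n)\lesssim\sqrt\lambda .
\end{equation}
Each crossing cluster has at least $n$ sites, so $\lambda\lesssim1/n$, and this gives the exponent $1/2$.

We bound $a(n)$ from \emph{below} in terms of $\lambda$. Take two independent configurations. Two paths of diameter $n$ in transversal directions intersect for at least $n^2$ relative positions. So, per unit volume, there are about $\lambda^2n^2$ pairs consisting of a crossing cluster $L$ of the first configuration and a long open path of the second that meets $L$.

Given $L$, the first configuration is still unexplored outside $L$ and its closed boundary. Hence the path, up to its first visit to that boundary, may as well be open in the first configuration. The site where it arrives is then a two-arm site. This suggests that
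\begin{equation}\label{idea2}
\lambda^2n^2\lesssim a(n).
\end{equation}
Together, \eqref{idea1} and \eqref{idea2} give $\lambda\lesssim n^{-4/3}$ and $a(n)\lesssim n^{-2/3}$.

The path may reach $L$ after travelling only a short distance, so what we actually prove is \eqref{idea2} with $a(n)$ replaced by the average of $a(s)$ over $s\leq 4n$. This is enough. The exponent $d/(d+2)$ comes from using the volume of $L$ as well as its diameter.

Replacing the configuration outside a cluster by an independent one is a standard device, see \cite{AN84}. Hutchcroft \cite{Hu22} compared touching clusters with independent clusters to bound the derivative of the susceptibility from below, and Cerf \cite{C15} used an independent connection to produce a two-arm site. The use of Brouwer's theorem for sums of paths is taken from \cite{BD}. The new step is to count intersections with sumset estimates and to feed the result back into \eqref{idea1}.

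For Theorems \ref{rsw} and \ref{point} we cut an open path into boundedly many pieces and reflect the pieces, much as in the unfolding of self-avoiding walks \cite{HW}. By an inequality of van den Berg and Kesten, the pieces may be placed in independent configurations, where they can be reflected freely. Returning to a single configuration costs one closed site per cut.

\section{Proof of Theorem \ref{twoarm}}

\subsection{Preliminaries}

A \emph{path} is a finite sequence of sites in which consecutive sites are equal or neighbours. Its \emph{displacement} is its last site minus its first. We often identify a path with its set of sites. For $W\subset\Z^d$, let $\parti W$ be the set of sites of $W$ with a neighbour outside $W$. Let $\parto W$ be the set of sites outside $W$ with a neighbour in $W$, and put $\overline W=W\cup\parto W$. We write $G$ for the group generated by permutations and sign changes of the coordinates.

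In this section $c$ and $C$ denote positive constants that depend only on $d$. We write $\P=\P_p$ and
\[
a(0)=1,\qquad a(s)=\P(\mathcal A(s))\quad(s\geq1).
\]
The sequence $a(s)$ is non-increasing.

Fix $n\geq2$, and put $Q=\Lambda(n)$ and $B=\Lambda(20n)$. Let $\cC$ be the collection of open clusters $L$ of the configuration restricted to $B$ such that $L$ meets $\parti B$ and $\overline L$ meets $Q$. Define
\[
m(L)=|\overline L\cap Q|,\qquad S_\theta=n^{-d}\,\E\sum_{L\in\cC}m(L)^\theta\quad(0\leq\theta\leq1).
\]
A site belongs to $\overline L$ for at most $2d$ clusters $L$, so
\begin{equation}\label{S1}
S_1\leq C.
\end{equation}

The next lemma is the estimate of \cite{AKN,GGR}, in the form used in \cite{C15}. We include its short proof.

\begin{lem}\label{akn}
If $p\geq1/(4d)$, then $a(21n)\leq C\sqrt{\log n}\;S_{1/2}+Cn^{-2d}$.
\end{lem}

\begin{proof}[Proof of Lemma \ref{akn}]
For $x\in Q$, let $F_x$ be the event that some neighbour of $x$ is joined to $\parti B$ by an open path in $B\setminus\{x\}$. This event is independent of the state of $x$. If $x$ is open, it lies in a cluster of $\cC$ exactly when $F_x$ occurs. If $x$ is closed, it lies in $\parto L$ for some $L\in\cC$ exactly when $F_x$ occurs. It lies in $\parto L$ for at least two such $L$ on the translate of $\mathcal A(21n)$ by $x$, because $B\subset x+\Lambda(21n)$. Hence
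\begin{align*}
\E\sum_{L\in\cC}|L\cap Q|&=p\sum_{x\in Q}\P(F_x),\\
\E\sum_{L\in\cC}|\parto L\cap Q|&\geq(1-p)\sum_{x\in Q}\P(F_x)+|Q|\,a(21n).
\end{align*}
With $h(L)=p\,m(L)-|L\cap Q|$, this gives
\begin{equation}\label{hsum}
p\,|Q|\,a(21n)\leq\E\sum_{L\in\cC}h(L).
\end{equation}

Explore the cluster $L$ in $B$ of a given site, one site at a time. The states found in $Q$ form an initial segment of an i.i.d.\ Bernoulli sequence. There are $m(L)$ of them, and $|L\cap Q|$ are open. By Hoeffding's inequality, for each $m\geq1$ the probability that $m(L)=m$ and $h(L)>t\sqrt m$ is at most $e^{-2t^2}$.

Every cluster of $\cC$ meets $\Lambda(n+1)$. Take $t^2=2d\log n$ and sum over the starting site and over $m\leq|Q|$. Outside an event of probability $Cn^{-2d}$, all $L\in\cC$ satisfy $h(L)\leq t\sqrt{m(L)}$. On the exceptional event we use $\sum_Lh(L)\leq2d|Q|$. Inserting these bounds in \eqref{hsum} proves the lemma.
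\end{proof}

\subsection{Sums of paths}

We first give a variant of the topological step of \cite{BD}.

\begin{lem}\label{topo}
Let $\pi_1,\dots,\pi_k$ be paths in $\Z^k$ with displacements $v_1,\dots,v_k$. Then
\[
|\pi_1+\dots+\pi_k|\geq k^{-k}\,|\det(v_1,\dots,v_k)|.
\]
\end{lem}

\begin{proof}[Proof of Lemma \ref{topo}]
We may assume that the matrix $V$ with columns $v_i$ is invertible. Interpolate $\pi_i$ linearly to a curve $c_i:[0,1]\to\R^k$, and extend it to $\R$ by $c_i(s+1)=c_i(s)+v_i$. The function
\[
b(s)=\sum_{i=1}^k\big(c_i(s_i)-s_iv_i\big),\qquad s\in\R^k,
\]
is continuous and bounded. For each $y\in\R^k$, Brouwer's theorem gives a fixed point $s$ of the map $s\mapsto V^{-1}(y-b(s))$. At this point $y=\sum_ic_i(s_i)$.

So the translates of $Z=\sum_ic_i([0,1])$ by the lattice $V\Z^k$ cover $\R^k$, and $Z$ has volume at least $|\det V|$. On the other hand, $Z$ is covered by the cubes of side $k$ centred at the points of $\pi_1+\dots+\pi_k$.
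\end{proof}

We also use the Pl\"unnecke--Ruzsa inequality for different summands \cite{R89}: for finite non-empty subsets $A,B_1,\dots,B_d$ of an abelian group,
\begin{equation}\label{ruzsa}
|B_1+\dots+B_d|\leq|A|^{1-d}\prod_{i=1}^d|A+B_i|.
\end{equation}

\begin{lem}\label{sumset}
Let $\pi$ be a path in $\Z^d$ whose displacement $v$ satisfies $\|v\|\geq n$. Let $A\subset\Z^d$ be a finite set that contains a path whose displacement $u$ satisfies $\|u\|\geq n$. Then
\[
\sum_{g\in G}|A-g\pi|\geq c\,\big(n^2+n|A|^{1-1/d}\big).
\]
\end{lem}

\begin{proof}[Proof of Lemma \ref{sumset}]
Since $-G=G$, we may replace $A-g\pi$ by $A+g\pi$. We prove the two lower bounds separately.

Assume without loss of generality that $|u_1|\geq n$. Choose $g\in G$ such that $w=gv$ satisfies $|w_2|\geq n$ and $u_1w_2\geq0\geq u_2w_1$. Then $u_1w_2-u_2w_1\geq n^2$. Project both paths onto the first two coordinates and apply Lemma \ref{topo} with $k=2$. This gives $|A+g\pi|\geq n^2/4$.

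For the second bound, choose $g_1,\dots,g_d\in G$ successively. Let $\nu$ be a Euclidean unit vector orthogonal to $g_1v,\dots,g_{j-1}v$. Let $g_j$ move a coordinate of $v$ of largest modulus to a position where $|\nu_i|$ is largest, and choose the signs so that $(g_jv)_i\,\nu_i\geq0$ for all $i$. Then $\langle g_jv,\nu\rangle\geq n/\sqrt d$. It follows that
\[
|\det(g_1v,\dots,g_dv)|\geq(n/\sqrt d)^d .
\]
By Lemma \ref{topo}, $|g_1\pi+\dots+g_d\pi|\geq cn^d$. By \eqref{ruzsa}, $|A+g_j\pi|\geq cn|A|^{1-1/d}$ for some $j$.
\end{proof}

\subsection{Long clusters have to touch}

The following proposition is the rigorous form of \eqref{idea2}.

\begin{prop}\label{touch}
For all $p$ and all $n\geq2$,
\[
n^3S_0^2+n^2S_0\,S_{1-1/d}\leq C\sum_{s=0}^{4n}a(s).
\]
\end{prop}

\begin{proof}[Proof of Proposition \ref{touch}]
\emph{Step 1: resampling.} Let $\omega$ and $\eta$ be independent configurations with law $\P$. For a set $L$, a site $z$ and $s\geq1$, let $E(z,s,L)$ be the event that $z\in\parto L$ and that there is an $\eta$-open path in $(z+\Lambda(s))\setminus\overline L$ from a neighbour of $z$ to $\parti(z+\Lambda(s))$. These events decrease in $s$. We claim that
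\begin{equation}\label{resample}
\E\sum_{L\in\cC(\omega)}\mathbf 1_{E(z,s,L)}\leq2d\,a(s)\qquad\text{for }z\in\Lambda(12n),\ 1\leq s\leq4n.
\end{equation}

For a fixed set $L$, the event $\{L\in\cC(\omega)\}$ depends only on the sites of $\overline L$, while $E(z,s,L)$ depends only on sites outside $\overline L$. So the left side of \eqref{resample} does not change if we use $\omega$ instead of $\eta$ in the definition of $E(z,s,L)$.

Suppose that the event then occurs for some $L\in\cC(\omega)$. One neighbour of $z$ is in $L$, and so is joined to $\parti B$. Another neighbour is outside $L$ and is joined to $\parti(z+\Lambda(s))$. Since $z+\Lambda(s)\subset B$, the translate of $\mathcal A(s)$ by $z$ occurs. At most $2d$ clusters are adjacent to $z$, and \eqref{resample} follows.

\smallskip
\emph{Step 2: marked paths.} In each possible cluster $K\in\cC$, fix a self-avoiding path $\pi_K$ that starts at a site $x_0\in\Lambda(n+1)$ and stops when it first reaches distance $2n$ from $x_0$. This path lies in $\Lambda(4n)$ and has diameter at most $4n$. Let $x_i=x_i(K)$ be its first site at distance $i$ from $x_0$. Let $\pi'_K$ be the part of $\pi_K$ from $x_n$ to $x_{2n}$. Its displacement has norm at least $n$.

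For $L\in\cC$ put $L^*=\overline L\cap\Lambda(4n)$. This set contains $\pi_L$ and has at least $m(L)$ elements.

Let $\omega'$ be a configuration independent of $\omega$. Fix $g\in G$ and $t\in\Lambda(8n)$, and put $\phi(x)=t+gx$ and $\eta=\omega'\circ\phi^{-1}$. Then $\eta$ has law $\P$ and is independent of $\omega$. The paths $\phi\pi_K$, for $K\in\cC(\omega')$, are disjoint, $\eta$-open and contained in $\Lambda(12n)$. For $L\in\cC(\omega)$ let
\[
\mathcal K(L)=\{K\in\cC(\omega'):\ \phi\pi'_K\cap L^*\neq\emptyset\}.
\]
We claim that
\begin{equation}\label{count}
n\,|\mathcal K(L)|\leq\sum_{z\in\overline L\cap\Lambda(12n)}\Big(1+2\sum_{s=1}^{4n}\mathbf 1_{E(z,s,L)}\Big).
\end{equation}

The left side counts the pairs $(K,i)$ with $K\in\mathcal K(L)$ and $0\leq i<n$. Given such a pair, follow $\phi\pi_K$ from $\phi x_i$ until it first visits $\overline L$. It does so, because $\pi'_K$ comes after $x_i$. Call the site of this visit $z(K,i)$, and put
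\[
s(K,i)=\|z(K,i)-\phi x_i\|\leq4n.
\]
Suppose that $s(K,i)\geq1$. The site preceding $z(K,i)$ is not in $\overline L$, so $z(K,i)\in\parto L$. Following the path backwards shows that $E(z(K,i),s(K,i),L)$ occurs.

Now fix a site $z$ such that $z(K,i)=z$ for some pair. Since the paths are disjoint, all such pairs have the same $K$. Let $s$ be the largest value of $s(K,i)$ among them. By the triangle inequality, each of them satisfies
\[
\big|\,i-\|z-\phi x_0\|\,\big|\leq s,
\]
so there are at most $1+2s$ of them. Moreover, $E(z,s',L)$ occurs for all $1\leq s'\leq s$. This proves \eqref{count}.

\smallskip
\emph{Step 3: averaging over isometries.} Sum \eqref{count} over $L\in\cC(\omega)$ and take expectations. By \eqref{resample},
\[
n\,\E\sum_{L\in\cC(\omega)}|\mathcal K(L)|\leq Cn^d\sum_{s=0}^{4n}a(s).
\]
We have $K\in\mathcal K(L)$ exactly when $t\in L^*-g\pi'_K$, and this set is contained in $\Lambda(8n)$. Summing over $t\in\Lambda(8n)$ and $g\in G$ therefore gives
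\[
n\,\E\sum_{L\in\cC(\omega)}\ \sum_{K\in\cC(\omega')}\ \sum_{g\in G}|L^*-g\pi'_K|\leq Cn^{2d}\sum_{s=0}^{4n}a(s).
\]
By Lemma \ref{sumset}, the innermost sum is at least $c\,(n^2+n\,m(L)^{1-1/d})$. Since $\omega$ and $\omega'$ are independent, the left side is at least $c\,n^{2d}\,(n^3S_0^2+n^2S_0S_{1-1/d})$.
\end{proof}

\subsection{Completion of the proof of Theorem \ref{twoarm}}

If $p<1/(4d)$, counting self-avoiding paths gives $a(n)\leq C2^{-n}$. So assume that $p\geq1/(4d)$. Write $\Sigma(n)=\sum_{s=0}^{4n}a(s)$. By H\"older's inequality,
\[
S_{1/2}^{\,4}\leq S_0^2\,S_1^2\qquad\text{and}\qquad S_{1/2}^{\,2+2/d}\leq S_0\,S_{1-1/d}\,S_1^{2/d}.
\]
Combine this with \eqref{S1}, Proposition \ref{touch} and Lemma \ref{akn}. For both choices
\[
(\beta,\theta)=\Big(3,\frac14\Big)\qquad\text{and}\qquad(\beta,\theta)=\Big(2,\frac d{2d+2}\Big)
\]
we obtain
\begin{equation}\label{rec}
a(21n)\leq C\sqrt{\log n}\,\big(n^{-\beta}\,\Sigma(n)\big)^{\theta}\qquad(n\geq2).
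\end{equation}
The error term of Lemma \ref{akn} has been absorbed, using $\Sigma(n)\geq1$.

Let $\alpha$ be the solution of $\alpha=\theta(\beta-1+\alpha)$. It equals $2/3$ for the first choice and $d/(d+2)$ for the second. For $N\geq2$ put
\[
M=\max_{0\leq s\leq N}(s+1)^{\alpha}a(s)\geq1.
\]
If $2\leq n\leq N/21$, then $\Sigma(n)\leq CMn^{1-\alpha}$, because $\alpha<1$. So \eqref{rec} gives
\[
a(21n)\leq C\sqrt{\log N}\,M^{\theta}\,n^{-\alpha}.
\]
Since $a$ is non-increasing and bounded by $1$, it follows that $M\leq C\sqrt{\log N}\,M^{\theta}$. As $\theta\leq1/2$, we conclude that $M\leq C\log N$. This proves Theorem \ref{twoarm}. \qed

\medskip
Corollary \ref{number} follows, since the expectation in it is at most $n^dS_0$, and Proposition \ref{touch} now gives $n^3S_0^2\leq Cn^{1-\gamma}\log n$.

\section{Proof of Theorems \ref{rsw} and \ref{point}}

\subsection{Folding a path}

Let $D\subset\Z^d$ be finite and let $A,B\subset D$. Write $T_D(A,B)$ for the smallest number of closed sites on a path in $D$ from $A$ to $B$.

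Let $\omega^1,\dots,\omega^k$ be independent configurations with law $\P_p$. A \emph{$k$-chain} is a path cut into $k$ consecutive, possibly empty, pieces, such that the $j$th piece is open in $\omega^j$. Let $q_k=q_k(A,B,D)$ be the probability that there is a $k$-chain in $D$ from $A$ to $B$.

\begin{lem}\label{chain}
For all $j,k\geq1$,
\[
\P_p\big(T_D(A,B)<jk\big)\geq q_{jk}\geq1-(1-q_k)^j.
\]
\end{lem}

\begin{proof}[Proof of Lemma \ref{chain}]
For the second inequality, divide $jk$ configurations into $j$ consecutive groups of $k$. A $k$-chain for any one group is a $jk$-chain, and the groups are independent.

It remains to show that $\P_p(T_D(A,B)<k)\geq q_k$ for every $k$. For $i\geq0$ let
\[
U_i=\{x\in D:T_D(A,\{x\})\leq i\},\qquad U_i^+=A\cup(\overline{U_i}\cap D).
\]
Then $U_0$ consists of the sites joined to $A$ by an open path in $D$. Further, $U_{i+1}$ consists of the sites that can be reached from $U_i^+$ by a path in $D$ whose sites outside $U_i^+$ are all open.

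The sets $U_0,\dots,U_i$ are found by examining only sites of $U_i^+$. So, given these sets, the states outside $U_i^+$ are still independent with parameter $p$. Hence the law of the sequence $(U_i)$ is unchanged if we construct $U_0$ from $\omega^1$ and, for $i\geq1$, construct $U_i$ from $U_{i-1}$ using $\omega^{i+1}$.

In this construction, piece number $i+1$ of any $k$-chain in $D$ starting in $A$ is contained in $U_i$. This is clear for $i=0$. For $i\geq1$ it follows by induction, because the piece starts in $U_{i-1}^+$ and is open in $\omega^{i+1}$. So $U_{k-1}$ meets $B$ whenever there is a $k$-chain from $A$ to $B$.
\end{proof}

\begin{lem}\label{fold}
Let $\Pi$ be a finite family of self-avoiding paths, and let $\Phi$ be a finite set of automorphisms of the lattice. Suppose that every $\pi\in\Pi$ can be cut into $k$ consecutive, disjoint, possibly empty pieces $W_1,\dots,W_k$ with the following property: for some $\phi_1,\dots,\phi_k\in\Phi$, the images $\phi_1W_1,\dots,\phi_kW_k$ form, in this order, a path in $D$ from $A$ to $B$. Then
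\[
q_k(A,B,D)\geq|\Phi|^{-k}\,\P_p(\text{some }\pi\in\Pi\text{ is open}).
\]
\end{lem}

\begin{proof}[Proof of Lemma \ref{fold}]
Fix a cutting and a sequence $(\phi_j)$ for each $\pi$. By a union bound, it suffices to prove the inequality without the factor $|\Phi|^{-k}$ when the sequence is the same for all $\pi$. We use the following inequality of van den Berg and Kesten \cite{BK85}:
\begin{equation}\label{bk}
\P_p(\text{some }\pi\text{ is open})\leq\P(\text{for some }\pi\text{, each }W_j\text{ is open in }\omega^j).
\end{equation}

To recall its proof, replace the sites one at a time by $k$ independent copies, the $j$th copy being used for the $j$th pieces. When a site $z$ is replaced, condition on all other states. Each $\pi$ uses $z$ in at most one piece. So either the conditional probability is $0$ both before and after the replacement, or it is $1$ both before and after, or it is $p$ before and at least $p$ after. This gives \eqref{bk}.

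If each $W_j$ is open in $\omega^j$, then the pieces $\phi_jW_j$ form a $k$-chain for the configurations $\omega^j\circ\phi_j^{-1}$. These are again independent with law $\P_p$.
\end{proof}

\subsection{Proof of Theorem \ref{point}}

We prove the following comparison, which is valid for every $p$. Here $\|x\|_1=\sum_i|x_i|$.

\begin{prop}\label{mms}
Let $\|x\|_1\leq\|y\|\leq N$ and $D=\Lambda((2d+1)N)$. Then
\[
\P_p\big(T_D(\{0\},\{x\})\leq d\big)\geq2^{-d(d+1)}\,\P_p\big(0\leftrightarrow y\text{ in }\Lambda(N)\big).
\]
\end{prop}

\begin{proof}[Proof of Proposition \ref{mms}]
By symmetry we may assume that $x$ and $y$ have non-negative coordinates and that $y_1=\|y\|$. Take a self-avoiding path from $0$ to $y$ in $\Lambda(N)$. We change the coordinates of its endpoint into those of $x$, in the order $2,\dots,d,1$. Let $w$ be the current endpoint and $j$ the coordinate being treated. If $w_j=x_j$ we do nothing.

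\begin{enumerate}[(a)]
\item Suppose that $w_j>x_j$, and put $h=(w_j+x_j)/2$. Cut the path just before its first site $z$ with $z_j>h$. To everything after the cut apply the reflection $z_j\mapsto2h-z_j$. The first reflected site is equal or adjacent to the last site before the cut, so we again have a path. Its endpoint has $j$th coordinate $x_j$, and the other coordinates are unchanged.

\item Suppose that $w_j<x_j$ and $j\neq1$, and put $h=w_1-x_j$. We check below that $h\geq0$. Also $h<w_1-w_j$. Cut the path just before its first site $z$ with $z_1-z_j>h$. To everything after the cut apply the reflection $(z_1,z_j)\mapsto(z_j+h,\,z_1-h)$. This reflection fixes the last site before the cut, so we again have a path. Its endpoint has $j$th coordinate $x_j$ and first coordinate $w_1-(x_j-w_j)$.
\end{enumerate}

Treating coordinate $j\geq2$ lowers $w_1$ by at most $x_j$, and initially $w_1\geq\|x\|_1$. Hence $h\geq0$ in (b), and $w_1\geq x_1$ when we come to the first coordinate. So the final path ends at $x$.

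We have made at most $d$ cuts, using at most $d$ reflections that depend only on $x$ and $y$. Each of the resulting pieces has been moved by the composition of a subset of these reflections, taken in order. Each reflection fixes a point of $[-N,N]^d$, so it increases $\|\cdot\|$ by at most $2N$. The final path therefore lies in $D$. Now apply Lemma \ref{fold} with $k=d+1$ and $|\Phi|\leq2^d$, and then Lemma \ref{chain}.
\end{proof}

Hammersley's inequality (\cite{H57}, see \cite[Corollary 2.3]{BD}) implies that for every $N\geq1$ there is a site $y$ with $\|y\|=N$ such that
\begin{equation}\label{hamm}
\P_{p_c}\big(0\leftrightarrow y\text{ in }\Lambda(N)\big)\geq c(d)\,N^{-(d-1)}.
\end{equation}
Take $N=\|x\|_1\leq d\|x\|$. Since $(2d+1)d\leq3d^2$, Theorem \ref{point} follows from Proposition \ref{mms}. \qed

\subsection{Proof of Theorem \ref{rsw}}

We start from a standard form of Kesten's finite-size criterion \cite{K82}.

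\begin{lem}\label{kesten}
For all integers $\ell\geq1$ and $K\geq2$,
\[
\P_{p_c}\big(\Lambda(\ell)\leftrightarrow\parti\Lambda(K\ell)\big)\geq(2K+1)^{-d}.
\]
\end{lem}

\begin{proof}[Proof of Lemma \ref{kesten}]
Call this probability $q$. A self-avoiding path from $0$ to $\parti\Lambda(JK\ell)$ contains $J$ successive disjoint pieces, where the $j$th piece joins $\ell u_j+\Lambda(\ell)$ to $\parti(\ell u_j+\Lambda(K\ell))$. Here $u_1=0$, $u_j\in\Z^d$ and $\|u_{j+1}-u_j\|\leq K$. By the BK inequality,
\[
\P_{p_c}\big(0\leftrightarrow\parti\Lambda(JK\ell)\big)\leq\big((2K+1)^dq\big)^J.
\]
By \eqref{hamm}, the left side does not decay exponentially in $J$.
\end{proof}

The theorem is trivial for $n\leq2$. For $n\geq3$ put $\ell=\lfloor n/3\rfloor\geq n/5$ and $M=\lceil5\rho\rceil$, so that $M\ell\geq\lceil\rho n\rceil$. Let
\[
D=\big([-\ell,M\ell]\times[-\ell,2\ell]^{d-1}\big)\cap\Z^d,
\]
and let $A$ and $B$ be the sets of sites of $D$ with first coordinate $0$ and $M\ell$ respectively. Every path in $D$ from $A$ to $B$ contains a crossing of a fixed translate of the box in the theorem. So, by Lemma \ref{chain}, it suffices to find $k$ and $c>0$, depending only on $d$ and $M$, such that $q_k(A,B,D)\geq c$ at $p_c$.

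Consider a self-avoiding path that starts in $\Lambda(\ell)$ and stops on first reaching $\parti\Lambda((M+1)\ell)$. Call a time an \emph{$i$-visit} if the $i$th coordinate is then a multiple of $\ell$, and this multiple is either the first one seen or different from the one at the previous $i$-visit. The values at consecutive $i$-visits differ by exactly $\ell$. Until the next $i$-visit, the coordinate stays within distance $\ell$ of its value at the latest one. Before the first $i$-visit, it stays within distance $\ell$ of its value at that visit.

Some coordinate has at least $M+1$ visits. Stop the path at the first time that some coordinate, say $i_0$, makes its $(M+1)$st visit. Every coordinate has then made at most $M+1$ visits.

We now transform each coordinate separately. The $i$-visits divide time into intervals. On each interval apply to the $i$th coordinate a map $z\mapsto\pm z+\ell b$ with $b\in\Z$. Choose these maps so that the values at the successive $i$-visits are sent to
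\[
0,\ell,2\ell,\dots,M\ell\quad\text{if }i=i_0,\qquad\qquad0,\ell,0,\ell,\dots\quad\text{if }i\neq i_0.
\]
A coordinate without visits stays in $(-\ell,\ell)$, and we leave it unchanged. Consecutive maps agree at the visit that separates them, so the result is a path. Discard the part before the first $i_0$-visit, and exchange coordinates $1$ and $i_0$. We obtain a path in $D$ from $A$ to $B$.

The retained part of the original path has been cut into at most $k=d(M+1)+1$ pieces. Each piece has been moved by a map $z\mapsto gz+\ell b$ with $g\in G$ and $b\in\Lambda(2M+1)$. The number of such maps depends only on $d$ and $M$. Apply Lemma \ref{fold} to the family of all retained parts. By Lemma \ref{kesten}, one of them is open with probability at least $(2M+3)^{-d}$. Hence $q_k(A,B,D)\geq c(d,M)$, which completes the proof. \qed

\end{document}
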